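\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\wt}{\widetilde}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\gog}{\mathfrak g}
\newcommand{\gm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}

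\title[Spencer's conjecture at generic points]{Spencer's conjecture at generic points and the generalized integrability problem for $G$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Spencer complex of any formally integrable elliptic linear system with $C^\infty$ coefficients is exact over an open dense set. No condition is imposed on the dimension, or on the singularities and multiplicities of the complex characteristic variety. We also prove a $C^\infty$ Cartan--K\"ahler theorem: the Taylor series of local solutions of a formally integrable elliptic nonlinear system are dense among its formal solutions. It follows that an elliptic generalized integrability problem for smooth $G$-structures which is formally solvable is solvable around each point of an open dense set.
\end{abstract}
\maketitle

\section{Introduction}

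Let $\wt G\subset\GL(V)$ be a Lie subgroup and $\wt P\to\wt M$ a $\wt G$-structure, whose frames we regard as isomorphisms $\wt e:V\to T_x\wt M$. Fix an $n$-dimensional subspace $W\subset V$, and let $G\subset\GL(W)$ be the group induced by the stabilizer of $W$ in $\wt G$. If all tangent spaces of a submanifold have the form $\wt e(W)$, the restrictions $\wt e|_W$ make up a $G$-structure on it. A $G$-structure $P\to M$ is \emph{immersible in $\wt P$} around a point if it is equivalent there to one obtained in this way. The \emph{generalized integrability problem} of Rosly--Schwarz and Santi \cite{RS,Sa} asks when this happens. For $W=V$ it is the local equivalence problem.

The cohomological obstructions of \cite{RS,Sa} belong to the formal theory of the problem. To go from formal to actual immersions one has to face a basic question on overdetermined systems: \emph{does a formally integrable system have solutions?} For real analytic data it does, by the Cartan--K\"ahler theorem. For smooth data it need not. There are formally equivalent $G$-structures that are not equivalent \cite{GS}, and CR structures that are nowhere immersible \cite{JT}. These examples derive from Lewy's operator and are not elliptic.

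For elliptic systems, Spencer conjectured in the 1960s that smoothness of the coefficients is enough: the complex of compatibility conditions of a formally integrable elliptic linear system should be locally exact (see \cite{Sp}, \cite[Ch.~X]{BCG} and, for more recent accounts, \cite{Kh,ST}). This is known for analytic coefficients \cite{Sp,Pa}, under the $\delta$-estimate \cite{Mk,Sw}, and in two independent variables \cite{Ka}. We prove it on an open dense set, with no further hypothesis.

\begin{theorem}\label{linear}
Let $\cR$ be a formally integrable elliptic linear system with $C^\infty$ coefficients on a manifold $M$. There is an open dense set $U\subset M$ such that, for every $x\in U$,
\begin{itemize}
\item[a)] the Spencer complex of $\cR$ is exact in all positive degrees on germs of smooth sections at $x$;
\item[b)] every finite jet of a formal solution at $x$ is the jet of a smooth local solution.
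\end{itemize}
\end{theorem}

In particular, if $\cR$ is defined by an operator $\cD$, then $\cD u=f$ is solvable near $x\in U$ whenever $f$ is smooth and satisfies the compatibility conditions. The estimates behind this theorem are stable enough to treat nonlinear systems. We denote by $\cR^\infty$ the space of formal solutions of $\cR$, with the projective limit topology.

\begin{theorem}\label{nonlinear}
Let $\cR$ be a formally integrable elliptic system of class $C^\infty$, possibly nonlinear. There is an open dense subset of $\cR^\infty$ with the following property. If $\mathbf u$ belongs to it and is based at $x$, then every finite jet of $\mathbf u$ is a limit of jets at $x$ of smooth local solutions of $\cR$.
\end{theorem}

We say that $P$ is \emph{formally immersible} in $\wt P$ if some prolongation of the equation for immersions contains a formally integrable equation fibered over $M$ (see \S\ref{gip}). This is the hypothesis under which the Cartan--K\"ahler theorem settles the analytic case.

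\begin{theorem}\label{gstructures}
Let $P\to M$ and $\wt P\to\wt M$ be smooth structures as above. Assume that the space $\wt\gog|_W\subset\operatorname{Hom}(W,V)$ of restrictions of elements of $\wt\gog=Lie(\wt G)$ contains no map of rank one. If $P$ is formally immersible in $\wt P$, then it is immersible around each point of an open dense subset of $M$.
\end{theorem}

Here $\wt P$ need not be homogeneous or analytic, and $\wt G$ need not be of finite type. The CR examples of \cite{JT} show that the hypothesis on $\wt\gog|_W$ cannot be omitted. We stress that Spencer's original statement concerns every point, and that we prove nothing at points outside $U$.

The main difficulty is that the complex characteristic variety may be singular and non-reduced over every point of $M$, so that one cannot expect subelliptic estimates. We show instead that, at a generic point, the system conjugated by $e^{\zeta\cdot x}$, $|\zeta|\le\tau$, can be solved on a polydisc of radius $(\log\tau/\tau)^{1/2}$ with a loss that is polynomial in $\tau$, \emph{uniformly in the complex covector $\zeta$}. On a small ball, a convex weight with slope at most $\tau$ gains an arbitrarily large power of $\tau$ over this distance. This absorbs the loss and allows the local solutions to be glued.

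In \S2 we define generic points and prove two algebraic lemmas. The local solutions are constructed in \S3 and glued in \S4. Theorems \ref{linear} and \ref{nonlinear} are proved in \S5. In \S6 we prove Theorem \ref{gstructures} and give an application to infinitesimal automorphisms.

Apart from the works already quoted, the closest earlier results are the Newlander--Nirenberg theorem and Malgrange's solution of the integrability problem for \emph{analytic} elliptic Lie equations \cite{Ma}. Several ingredients of our proof have classical sources. Differentiation along an arc, as in Lemma \ref{arc}, is the idea of Teissier's idealistic Bertini theorem and of generic Verdier regularity \cite{Te,Ve}. Lemma \ref{division} is Grauert--Hironaka division, and is close to the $\delta$-Poincar\'e estimate \cite{EGS}. The use of convex weights goes back to Treves and H\"ormander. The kernels of \S4 are modelled on those of Berndtsson and Passare \cite{BP} for constant coefficients, and the auxiliary determined equation in \S5 follows Malgrange.

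\section{Elliptic complexes at generic points}

\subsection{\it The complex of an elliptic system.}\label{complex}
We recall what we need from the formal theory; see \cite{Go1,Go2,Sp,BCG,Se}. An equation $\cR\subset J^k$, fibered over $M$, is \emph{formally integrable} if its prolongations $\cR^l\subset J^l$ are submanifolds and the projections $\cR^{l+1}\to\cR^l$ are surjective submersions. It is \emph{elliptic} if its symbol contains no non-zero element $\xi^k\otimes v$ with $\xi$ real.

Our theorems are local. After prolonging and taking derivatives as new unknowns, we may assume that $\cR$ is an involutive elliptic first order equation
\[
\cE(u):=\cE(x,u,\partial u)=0
\]
on an open set of $\bR^n$, with $\cE$ submersive in $\partial u$. Its linearization at a formal solution is the first operator of a complex
\begin{equation}\label{C}
C^0\xrightarrow{D}C^1\xrightarrow{D}\cdots\xrightarrow{D}C^n\to0,\qquad D=A^0+\sum_i A^i\partial_i,
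\end{equation}
of first order operators between trivial bundles, which we complexify. It has two properties:
\begin{itemize}
\item[(C1)] it is exact in positive degrees on formal power series;
\item[(C2)] the symbol sequence $\sigma(\xi)=\sum A^i\xi_i$ is exact in all degrees for real $\xi\ne0$.
\end{itemize}
In the linear case the coefficients are smooth functions on an open set $Y\subset\bR^n$, and the cohomology of \eqref{C} on smooth germs is the Spencer cohomology of $\cR$. In the nonlinear case they are smooth functions of a finite jet on an open set $Y\subset\cR^\infty$, and $\partial_i$ acts on them as the total derivative.

In both cases $Y$ is a Baire space. Each $y\in Y$ determines a formal complex $D^y$, obtained by replacing each coefficient $a$ with the series $\sum_\beta\partial^\beta a(y)x^\beta/\beta!$.

\subsection{\it Generic points.}\label{generic}
Let $\cA$ be the countable ring generated by the coefficients of \eqref{C} and all their derivatives. We call $y\in Y$ \emph{generic} if every element of $\cA$ that vanishes at $y$ vanishes near $y$. The non-generic points form a countable union of boundaries of closed sets, hence a meagre set.

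Fix a generic $y$. The values at $y$ of the elements of $\cA$ generate a countable field $\bF\subset\bC$. By genericity the $\partial_i$ induce commuting derivations of $\bF$. Let $\bF[\partial]$ be the corresponding ring of differential operators and $N=\operatorname{rank}C^0$. The pairing $(Q,u)\mapsto(Qu)(0)$ identifies $\bC[[x]]$ with the dual of $\bC\otimes_\bF\bF[\partial]$. Hence, by (C1), right multiplication of row vectors by the matrices $D$ gives a free resolution $C_\bullet$ of a left module
\[
\cM=\bF[\partial]^N/\cN .
\]
We write $\cN_d$ for the space of elements of $\cN$ of order at most $d$.

Writing coefficients on the left, we regard $\bF[\partial]^N_{\le d}$ as a subset of the space $V_d$ of $\bC^N$-valued polynomials of degree at most $d$. For $\zeta\in\bC^n$ and $\lambda>0$, let $g=g_{\zeta,\lambda}$ be the substitution $q(\xi)\mapsto q(\zeta+\lambda z)$. It acts on $V_d$ and on its exterior powers, which we norm by means of the monomial bases.

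\begin{lemma}\label{arc}
Let $p\in\Lambda^eV_d$ be non-zero with coordinates in $\bF$, and let $\partial^\beta p$ be obtained by differentiating its coordinates. There are constants $C_\beta$ such that
\[
|g\,\partial^\beta p|\le C_\beta(\tau/\lambda)^{|\beta|}\,|g\,p|\qquad\text{whenever }|\zeta|\le\tau\text{ and }1\le\lambda\le\tau .
\]
\end{lemma}

\begin{proof}
The quotient $|g\,\partial^\beta p|/((\tau/\lambda)^{|\beta|}|gp|)$ is a semialgebraic function of $(\tau,\zeta,\lambda)$. By curve selection it suffices to bound it along any arc in the given region whose coordinates are Puiseux series in $t\to0^+$.

Extend $\partial_i$ to a derivation of the field $\bC$, and then coefficientwise to formal Puiseux series. This derivation does not lower the order in $t$. For any $q\in\Lambda^eV_d$ we have, along the arc,
\[
\partial_i(gq)=g\,\partial_iq+B_i\,gq ,
\]
where $B_i$ is the action on $\Lambda^eV_d$ of the vector field $\lambda^{-1}(\partial_i\zeta+z\,\partial_i\lambda)\cdot\partial/\partial z$. The entries of $B_i$ have order at least $\operatorname{ord}(\tau/\lambda)$, and $\operatorname{ord}(\tau/\lambda)\le0$. Therefore
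\[
\operatorname{ord}(g\,\partial_iq)\ge\operatorname{ord}(\tau/\lambda)+\operatorname{ord}(gq).
\]
Applying this $|\beta|$ times gives the claim.
\end{proof}

\begin{remark}
This is where genericity enters. The estimate fails for the operator $p=\partial_1^2+x_1\partial_2^2$ at $x_1=0$, as one sees by taking $\zeta=(0,\tau)$.
\end{remark}

\subsection{\it Division with bounds.}
Let $S=\bC[h,z_1,\dots,z_n]$. Given weights $w_1,\dots,w_n\ge1$, we norm $S$ and free $S$-modules by $\|\sum c_{l\alpha}h^lz^\alpha\|=\sum|c_{l\alpha}|w^\alpha$.

\begin{lemma}\label{division}
Let $(\bar F_\bullet,\mathsf d)$ be a finite graded free resolution over $S$. For suitable weights there is a bounded, degree preserving, $\bC$-linear map $s:\bar F_\bullet\to\bar F_{\bullet+1}$ with $\mathsf ds+s\mathsf d=1$ on $\bar F_j$ for $j\geq1$.
\end{lemma}

\begin{proof}
Take homogeneous Gr\"obner bases of the images of $\mathsf d$, ordering monomials first by position and then lexicographically with $z_1>\dots>z_n>h$. Choose $1\ll w_n\ll\dots\ll w_1$, and then rescale the free generators, so that in each Gr\"obner basis element the leading term has at least twice the norm of the rest.

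Assign one basis element to each reducible monomial. A division step then at least halves the norm of what remains to be reduced, so the quotients depend linearly and boundedly on the dividend. Lifting the basis elements through $\mathsf d$, we get a bounded graded map $\gamma$ with $\mathsf d\gamma\mathsf d=\mathsf d$. Put $s=\gamma(1-\gamma\mathsf d)$.
\end{proof}

\section{Homotopies with polynomial loss}

\subsection{\it Good complexes.}
Let $\Delta(\rho)\subset\bC^n$ be the polydisc of radius $\rho$ centred at $0$, and $\|\cdot\|_\rho$ the supremum norm on it. Put $\eta=1/(10n+10)$. For a formal complex $D$ and an integer $L$, let $D_{L,\zeta}$ be obtained from $e^{-\zeta\cdot x}De^{\zeta\cdot x}$ by truncating the coefficients at order $6L$.

\begin{definition}\label{good}
The complex $D$ is \emph{$(L,T)$-good} if, whenever
\[
\tau\ge T,\qquad|\zeta|\le\tau,\qquad\tau^{-2/3}\le\rho\le(\log\tau/\tau)^{1/2},
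\]
there are linear maps $\kappa$, from bounded holomorphic sections of $C^j$ on $\Delta(\rho)$ to holomorphic sections of $C^{j-1}$ on $\Delta(2\rho/L)$, such that for all $j\ge1$
\[
\|\kappa f\|_{2\rho/L}\le\tau^{\eta L}\|f\|_\rho,\qquad
\|(D_{L,\zeta}\kappa+\kappa D_{L,\zeta}-1)f\|_{\rho/L}\le\tau^{-L}\|f\|_{2\rho}.
\]
\end{definition}

\begin{proposition}\label{local}
Let $y$ be generic and let $L_0$ be given. Then $D^y$ is $(L,T)$-good for some integers $L\ge L_0$ and $T$.
\end{proposition}

\begin{proof}
Suppose not. For each $L\ge L_0$ there is then a triple $(\tau,\zeta,\rho)$ as in Definition \ref{good} for which no $\kappa$ exists, with $\tau$ as large as we please. Enumerate $\bF$. We require that $\tau\ge e^L$, and that $\tau\ge\sum_{|\beta|\le6L}|\partial^\beta a|$ for the first $L$ elements $a\in\bF$. All objects below are sequences indexed by $L$. Limits and inequalities are understood along a fixed free ultrafilter, and constants do not depend on $L$.

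\smallskip\noindent\emph{Step 1: a local ring.}
Put
\[
q=\lceil L\log\tau\rceil,\qquad X=4x/\rho,\qquad\lambda=4q/\rho,\qquad z_i=\frac1q\frac{\partial}{\partial X_i}=\frac1\lambda\frac{\partial}{\partial x_i}.
\]
Then
\begin{equation}\label{scales}
1\le\lambda\le\tau,\qquad\rho\le\tau^{-1/3},\qquad\tau\rho/\lambda\le1/L .
\end{equation}
Consider sequences of holomorphic functions of $X$ on a neighbourhood of $\overline{\Delta(3)}$, which is independent of $L$ and may be shrunk. Such a sequence is \emph{moderate} if it is bounded by $\tau^b$ for some constant $b$, and \emph{negligible} if it is bounded by $\tau^{b-2L}$ for some constant $b$.

Let $\cO'$ be the ring of moderate sequences modulo negligible ones. Let $\cO\subset\cO'$ consist of the classes of sequences that converge uniformly to a constant. It is a local ring, with maximal ideal $\gm$ and residue field $\bC$, and $\cO'=\cO[\tau]$ is a localization of it. The derivations $z_i$ send $\cO$ into $\gm$. Hence the ring of operators $\cO[z]$ reduces modulo $\gm$ to the commutative ring $\bC[z]$.

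For $a\in\bF$ let $\iota(a)=\sum_{|\beta|\le6L}\partial^\beta a\;x^\beta/\beta!$. By \eqref{scales} and the choice of $\tau$, the map $\iota:\bF\to\cO'$ is a homomorphism of differential rings. It extends to $\bF[\partial]\to\cO'[z]$ by $\partial_i\mapsto\zeta_i+\lambda z_i$, and then it sends $D$ to $D_{L,\zeta}$. Since $\bF$ is a field, $\cO'\otimes_\bF C_\bullet$ is a free resolution of $\cM'=\cO'\otimes_\bF\cM$ over $\cO'[z]$.

\smallskip\noindent\emph{Step 2: a lattice in $\cM'$.}
Fix $d$, and let $p$ be the exterior product of a basis of $\cN_d$. The Pl\"ucker vector of $\cO'\cN_d\subset\cO'[z]^N_{\le d}$ is
\[
\sum_{|\beta|\le6L}g\,\partial^\beta p\;x^\beta/\beta!,\qquad g=g_{\zeta,\lambda}.
\]
Divide it by $|gp|$, which is a unit of $\cO'$. Each term with $\beta\neq0$ tends to zero, by Lemma \ref{arc} and \eqref{scales}. Moreover $\|g^{\pm1}\|\le\tau^b$ for some $b$, so the sum of all terms with $|\beta|>6b+6$ tends to zero, because $\rho\le\tau^{-1/3}$. The normalized vector thus has coordinates in $\cO$, and one of them is a unit.

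By Cramer's rule $\cO'\cN_d$ has an echelon basis with entries in $\cO$. Therefore
\[
\cM_d:=\cO[z]^N_{\le d}\big/\big(\cO'\cN_d\cap\cO[z]^N_{\le d}\big)
\]
is a free $\cO$-module of finite rank.

\smallskip\noindent\emph{Step 3: a normalized resolution.}
The sum $\bigoplus_d\cM_d$ is a finitely generated graded module over the Rees ring $\bigoplus_d\cO[z]_{\le d}h^d$. The reduction of this ring modulo $\gm$ is $S$. Choose a finite graded free resolution $\bar F_\bullet$ of the reduced module, with $\bar F_j=\bigoplus_iS(-a_{ji})$ and $0\le a_{ji}\le a$.

This resolution lifts to the Rees ring. Indeed, lifted generators generate, by Nakayama's lemma in each degree. The resulting surjection splits over $\cO$ in each degree, so its kernel again has free graded pieces and reduces to the kernel of the reduction. We can therefore repeat the argument, and the last kernel is zero.

Setting $h=1$ and inverting $\tau^{-1}$, we obtain a second free resolution of $\cM'$. Its differentials are matrices $F$ of operators with coefficients in $\cO$. They respect the order filtrations shifted by the $a_{ji}$, and they reduce to the constant coefficient matrices $\bar F$.

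Two free resolutions of one module are homotopy equivalent. Letting matrices act on columns of functions, we find differential operators $\Phi,\Psi,H$, of fixed order and with moderate coefficients, such that
\begin{equation}\label{equiv}
F\Phi=\Phi D_{L,\zeta},\qquad D_{L,\zeta}\Psi=\Psi F,\qquad1-\Psi\Phi=D_{L,\zeta}H+HD_{L,\zeta},\qquad F^2=0,
\end{equation}
up to operators with negligible coefficients.

\smallskip\noindent\emph{Step 4: solving on jets of order $q$.}
Take the weights $w$ of Lemma \ref{division}. Let $J^j$ be the space of columns $u=(u_i)$, where $u_i$ is a jet of order $q-a_{ji}$ at $X=0$, with the norm
\[
\|u\|_J=\max_{i,\alpha}|(z^\alpha u_i)(0)|\,w^{-\alpha}.
\]
It is dual to the part of degree $q$ of $\bar F_j$. So the complex $(J^\bullet,\bar F)$ has a homotopy $\bar\kappa$ in positive degrees whose norm is bounded independently of $q$.

Since $(z^\alpha X_lu)(0)=(\alpha_l/q)(z^{\alpha-e_l}u)(0)$, multiplication by $X_l$ has norm at most $1$. Hence multiplication by a holomorphic function $c$ has norm at most $2^n\sup_{\Delta(2)}|c|$. It follows that $F:J^j\to J^{j+1}$ satisfies $\|F-\bar F\|\to0$, and that $\|F^2\|$ is negligible. In positive degrees $Z=F\bar\kappa+\bar\kappa F$ therefore tends to $1$, and it commutes with $F$ up to a negligible error. Then $\kappa^F=\bar\kappa Z^{-1}$ is bounded, and $F\kappa^F+\kappa^FF-1$ is negligible on $J^j$ for $j\ge1$.

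We let $\kappa^F$ act on holomorphic functions through their jets, and we regard its values as polynomials. Cauchy's inequalities and the definition of the norm give
\[
\|\text{jet of }f\|_J\le\sup_{\Delta(1)}|f|,\qquad|u(X)|\le e^{Cq|X|}\|u\|_J\quad(u\in J^j).
\]
In particular $\kappa^F$ is moderate as a map from functions on $\Delta(1)$ to functions on $\Delta(9/L)$.

Let $|f|\le1$ on $\Delta(2)$ and put $e=(F\kappa^F+\kappa^FF-1)f$. The Taylor polynomial of $e$ of order $q-a$ is negligible on $\Delta(9/L)$. Since $|e|\le e^{Cq}$ on $\Delta(1)$, the Taylor remainder is at most
\[
2e^{Cq}(9/L)^{q-a}\le e^{-3q}\le\tau^{-3L}
\]
on $\Delta(9/L)$. So $e$ is negligible there.

Finally put $\kappa=\Psi\kappa^F\Phi+H$. By \eqref{equiv}, it satisfies the two inequalities of Definition \ref{good} with constants $\tau^b$ and $\tau^{b-2L}$, for some $b$ independent of $L$. For large $L$ this contradicts the choice of $(\tau,\zeta,\rho)$.
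\end{proof}

\subsection{\it The open dense set.}

\begin{corollary}\label{open}
Given $L_0$, there is an open dense set $U\subset Y$ each point of which has a neighbourhood where all the complexes $D^y$ are $(L,T)$-good, for one pair $(L,T)$ with $L\ge L_0$.
\end{corollary}

\begin{proof}
The set $Y_{L,T}$ of points where $D^y$ is $(L,T)$-good is closed. Indeed $D_{L,\zeta}$ depends continuously on $y$, and by Montel's theorem we can pass to the limit in the maps $\kappa$ along an ultrafilter. By Proposition \ref{local} these countably many closed sets cover $Y$ up to a meagre set. By Baire's theorem the union of their interiors is dense.
\end{proof}

\section{Solvability on small balls}

In view of the nonlinear problem, we allow sequences that are only approximately complexes. For Theorem \ref{linear} one may take $\eps=0$ throughout this section. We write $B_r\subset\bR^n$ for the ball of radius $r$ centred at $0$.

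\begin{proposition}\label{ball}
There is $L_0=L_0(n)$ with the following property. Given $L\ge L_0$, $T$, $\Gamma\geq1$ and the ranks of the $C^j$, there are $k_0$, $r_0$ and $C$ for which the following holds. Let $r\le r_0$ and $0\le\eps\le1$, and let $D$ be a sequence \eqref{C} of smooth operators on $\overline B_r$ such that
\begin{itemize}
\item[a)] the coefficients have $C^{k_0}$-norm at most $\Gamma$, and the symbol $\sigma=\sigma(x,\zeta)$ satisfies $\sigma\sigma^*+\sigma^*\sigma\ge|\zeta|^2/\Gamma$ when $|\operatorname{Re}\zeta|\le|\operatorname{Im}\zeta|/\Gamma$;
\item[b)] the coefficients of $D\circ D$ have $C^{k_0}$-norm at most $\eps$;
\item[c)] at each point, the Taylor coefficients of $D$ up to order $6L$ are within $\eps$ of those of an $(L,T)$-good complex.
\end{itemize}
Then for every smooth section $f$ of $C^j$ over $\overline B_r$, $j\ge1$, there is a $C^2$ section $v$ of $C^{j-1}$ over $B_r$ such that, for $0<\delta\le1/2$,
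\begin{align*}
\|v\|_{C^2(B_{(1-\delta)r})}&\le r^{-C/\delta^3}\|f\|_{C^{k_0}},\\
\|Dv-f\|_{C^1(B_{(1-\delta)r})}&\le r^{-C/\delta^3}\big(\|Df\|_{C^{k_0}}+\eps\|f\|_{C^{k_0}}\big).
\end{align*}
\end{proposition}

The proof occupies the rest of this section. The radius $r$ is always small, and constants do not depend on $r$, $\eps$ or $D$. Estimates for derivatives are needed only up to an order depending on $n$ and $L$; this determines $k_0$. We write $m_0$ for a number that depends only on $n$ and is enlarged finitely many times.

\subsection{\it The weight and the kernels.}
Let $\omega$ be a large constant, to be fixed in \S\ref{end}. For $y\in B_r$ put $s=1-|y|^2/r^2$ and
\[
\varphi=\omega^2\log(1/r)\,s^{-3},\qquad\tau=6\omega\log(1/r)\,r^{-2}s^{-4},\qquad\rho=(\log\tau/\tau)^{1/2}.
\]
The gradient of $\varphi$ is $\varphi'=\omega\tau y$, and its Hessian is at least $\omega\tau$. Also $\tau\ge(rs)^{-2}$ and $\rho\le2\omega^{-1/2}rs$. Hence
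\[
|\varphi'|\le\tau,\qquad|\partial^\beta\varphi'|+|\partial^\beta\tau|\le C\tau^{1+|\beta|/2}.
\]
If $x$ is real and $|x-y|\le\rho(y)$, then $x\in B_r$, $\frac12\le\tau(x)/\tau(y)\le2$, and
\begin{equation}\label{convex}
\varphi'(y)\cdot(x-y)\le\varphi(x)-\varphi(y)-\tfrac14\omega\tau(y)|x-y|^2 .
\end{equation}
From now on $\tau$ and $\rho$ are evaluated at $y$. For $\xi\in\bR^n$ we put
\[
\zeta=i\xi+\varphi'(y),\qquad\mu=\tau+|\xi|.
\]

A \emph{kernel} is an expression $G=e^{\zeta\cdot(x-y)}a(x,y,\xi)$, where the \emph{amplitude} $a$ is a differential form in $\xi$ with values in $\bigoplus_{j,k}\operatorname{Hom}(C^k,C^j)$. We call $j$ the \emph{level} of a component. We write $G\in S^m$ if, for $x,y\in B_r$,
\[
|\partial_x^\alpha\partial_y^\beta\partial_\xi^\gamma a|\le C\mu^{m+|\beta|/2-|\gamma|}.
\]

Let $DG$ denote the action of $D$ in $x$, and let $G\circ D=GA^0(y)-\sum_i\partial_{y_i}(GA^i(y))$. On the component with values in $\operatorname{Hom}(C^k,C^j)$ we put
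\[
D''G=(-1)^{j-k}(d_\xi G-G\circ D),\qquad\nabla=D+D''.
\]
The operators $D$ and $D''$ anticommute. By (b), $\nabla^2$ maps $S^m$ into $\eps S^{m+3}$.

Let $I(G)$ be the operator whose Schwartz kernel is the oscillatory integral in $\xi$ of the $n$-form part of $(2\pi)^{-n}G$. Then
\begin{equation}\label{integral}
I(\nabla G)=D\,I(G)-(-1)^{j-k}I(G)\,D .
\end{equation}

\subsection{\it A closed kernel for the identity.}
Consider kernels whose amplitude is polynomial in $\xi$. On amplitudes, $d_\xi$ acts as the ordinary differential plus $i\theta\wedge$, where $\theta=(x-y)\cdot d\xi$. Let $\vartheta=\sum_l\partial_{x_l}\,\iota_{\partial/\partial\xi_l}$. On $p$-forms,
\[
\vartheta(\theta\wedge\cdot)+\theta\wedge\vartheta=(x-y)\cdot\partial_x+n-p .
\]
Integration along the segment from $y$ to $x$ inverts this operator if $p<n$. If $p=n$, it does so on forms that vanish at $x=y$. This gives a homotopy for $\theta\wedge$.

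The ordinary differential lowers the degree in $\xi$. A finite perturbation series therefore gives an operator $H$, linear over functions of $y$, with two properties. On $p$-forms with $p<n$ we have $d_\xi H+Hd_\xi=1$. For an $n$-form $G$, the amplitude of $G-d_\xi HG$ is independent of $x$. Since $I$ is injective on kernels of this last kind, $G=d_\xi HG$ for every $n$-form $G$ with $I(G)=0$.

Let $\Theta^{(n)}=e^{\zeta\cdot(x-y)}\operatorname{id}\,d\xi_1\wedge\dots\wedge d\xi_n$. Then $I(\Theta^{(n)})=1$, so $I(\nabla\Theta^{(n)})=0$. For $p=n,\dots,1$ we apply $\pm H$ to the $p$-form part of $\nabla(\Theta^{(n)}+\dots+\Theta^{(p)})$, and obtain a $(p-1)$-form $\Theta^{(p-1)}$ that cancels it, up to terms coming from $\nabla^2$. The sum $\Theta=\sum_p\Theta^{(p)}$ satisfies
\[
\Theta\in S^{m_0},\qquad\nabla\Theta\in\eps S^{m_0},\qquad I(\Theta)=1,
\]
and its components have $j-k+p=n$.

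\subsection{\it High frequencies.}
Let $\chi=\chi(\xi/\tau)$ vanish for $|\xi|\le\Gamma\tau$ and equal $1$ for $|\xi|\ge2\Gamma\tau$. By (a), the matrix
\[
Q=\chi\,\sigma^*(\sigma\sigma^*+\sigma^*\sigma)^{-1},\qquad\sigma=\sigma(x,\zeta),
\]
is a symbol of order $-1$. By (b), $\sigma Q+Q\sigma-\chi$ is $\eps$ times a symbol of order $0$.

On amplitudes $D$ acts as $\sigma+D$. The anticommutator of $D''$ and $Q$ has order zero as a differential operator, and each of its terms contains a first derivative of $Q$ in $y$ or $\xi$. Therefore
\[
Z:=\nabla Q+Q\nabla=\chi+Z_1+\eps Z_2,
\]
where $Z_1$ maps $S^m$ into $S^{m-1/2}$ and $Z_2$ preserves $S^m$. Also $[\nabla,Z]=[\nabla^2,Q]$. Put
\[
\Theta_1=(1-Z)^{6L}\Theta,\qquad\cK_0=Q\sum_{l<6L}(1-Z)^l\Theta .
\]
Both kernels lie in $S^{m_0}$. Modulo $\eps S^{m_0}$ we have
\begin{equation}\label{high}
\Theta=\Theta_1+\nabla\cK_0,\qquad\nabla\Theta_1=0,\qquad\Theta_1\in S^{-2L}\ \text{ on }\ |\xi|\ge2\Gamma\tau ,
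\end{equation}
provided $L\ge m_0$.

\subsection{\it Low frequencies.}
We write $G=O(\nu)$ if $G$ vanishes for $|\xi|\ge3\Gamma\tau$, is holomorphic in $x$ for $x-y\in\Delta(c\rho)$, and satisfies there
\[
|\partial_{y,\xi}^\beta G|\le C\tau^{\nu+2|\beta|}\,|e^{\zeta\cdot(x-y)}| .
\]
The constant $c\in(0,1)$ will be decreased finitely many times. It depends on $n$, $L$ and $\Gamma$, but not on $\omega$. Put $m=\eta L$, and assume $m\ge m_0$.

Let $\psi=\psi(\xi/\tau)$ equal $1$ for $|\xi|\le2\Gamma\tau$ and vanish for $|\xi|\ge3\Gamma\tau$. Define $\Theta_2$ by replacing the amplitude of $\psi\Theta_1$ with its Taylor polynomial of order $6L$ in $x$ at $x=y$. Define $\wt D$ by doing the same to the coefficients of $D$. Since $\rho^{6L}\le\tau^{-2L}$, \eqref{high} gives
\begin{equation}\label{theta2}
\Theta_2=O(m),\qquad(\wt D+D'')\Theta_2=O(-L)+\eps O(m).
\end{equation}
The operators $\wt D$ and $D''$ map $O(\nu)$ into $O(\nu+m)$. For the same reason as above, $\wt D^2$, $D''^2$ and $\wt DD''+D''\wt D$ map $O(\nu)$ into $O(\nu+m-L)+\eps O(\nu+m)$.

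Take a partition of unity $\chi_l(y,\xi)$ of bounded multiplicity, by cells of diameter comparable to $\tau^{-2}$, with $|\partial^\beta\chi_l|\le C\tau^{2|\beta|}$. Choose a point $(y_l,\xi_l)$ in each cell, with corresponding covector $\zeta_l$. On that cell $|\zeta-\zeta_l|\le1$.

For the cells meeting $|\xi|\le3\Gamma\tau$, use (c) at $y_l$ and apply Definition \ref{good} with the covector $\zeta_l$, the parameter $(3\Gamma+2)\tau(y_l)$, and a radius that is a small fixed multiple of $\rho(y_l)$. Translating and conjugating by $e^{\zeta_l\cdot x}$, we get operators $\kappa_l$ on holomorphic functions of $x$ near $y_l$. They commute with differentiation in $y$ and $\xi$. Put
\[
\kappa G=\sum_l\chi_l\,\kappa_lG .
\]
The functions $\chi_l$ commute with $\wt D$. On the $l$-th cell, $\wt D$ differs from the truncated good complex by coefficients of size $C(\rho^{6L}+\eps)$. Hence, after decreasing $c$, on levels $j\ge1$,
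\begin{equation}\label{kappa}
\kappa:O(\nu)\to O(\nu+m),\qquad\wt D\kappa+\kappa\wt D-1:O(\nu)\to O(\nu+m-L)+\eps O(\nu+2m).
\end{equation}

Let superscripts now denote levels. Starting from $\cK^n=0$, define for $j=n,\dots,1$
\[
G^j=\Theta_2^j-D''\cK^j,\qquad\cK^{j-1}=\kappa G^j,\qquad E^j=\wt D\cK^{j-1}-G^j .
\]
By induction $\cK^j=O(2(n-j)m)$. Put $E^{n+1}=0$. Modulo $O((2n+1)m-L)$ and multiples of $\eps$, \eqref{theta2} and \eqref{kappa} give
\[
\wt DG^j\equiv-D''\Theta_2^{j+1}+D''(G^{j+1}+E^{j+1})\equiv D''E^{j+1},\qquad E^j\equiv-\kappa\wt DG^j .
\]
Thus $E^j=O((4n+2)m-L)+\eps O(L)$. By the choice of $\eta$, the sum $\cK=\sum_j\cK^j$ satisfies
\begin{equation}\label{low}
\cK=O(L/2),\qquad\Theta_2=(\wt D+D'')\cK+O(-L/2)+\eps O(L)\quad\text{on levels }j\ge1 .
\end{equation}

\subsection{\it End of the proof.}\label{end}
Let $\beta=\beta((x-y)/\rho)$ equal $1$ for $|x-y|\le c\rho/2$ and have support in $|x-y|<c\rho$. Put $K=I(\beta(\cK_0+\cK))$. It is properly supported in $B_r$ and lowers the degree by one. Let $\cX^{a,b}$ be the space of $C^a$ sections on $B_r$ with finite norm
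\[
\max_{|\alpha|\le a}\ \sup\ \tau^{-b}e^{-\varphi}|\partial^\alpha f| .
\]

Call an operator \emph{tame} if it maps $\cX^{a',b}$ boundedly into $\cX^{a,b+C}$, uniformly in $r$, where $a'$ depends only on $a$ and $n$. The operator $I(\beta G)$ is tame if $G\in S^{m_0}$. To see this, use \eqref{convex} and integrate by parts in $y$ against $e^{i\xi\cdot(x-y)}$: each integration gains $(1+|\xi|)^{-1/2}$ and costs a power of $\tau$. It is also tame if $G$ vanishes for $|\xi|\geq3\Gamma\tau$ and the $x$-derivatives of its amplitude are bounded by powers of $\tau$.

Since $I(\beta\Theta)=1$, equations \eqref{integral}, \eqref{high} and \eqref{low} give
\begin{equation}\label{homotopy}
DK+KD=1-R-\eps R'\qquad\text{on }C^j,\ j\ge1,
\end{equation}
with $K$ and $R'$ tame. The operator $R$ collects the following terms:
\begin{itemize}
\item[1)] the part of order $-2L$ of $(1-\psi)\Theta_1$;
\item[2)] the Taylor remainders $\psi\Theta_1-\Theta_2$ and $(D-\wt D)\cK$;
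\item[3)] the term $O(-L/2)$ in \eqref{low};
\item[4)] the commutator $[\nabla,\beta](\cK_0+\cK)$.
\end{itemize}
We claim that, for any given $a_1$ depending only on $n$, and for $L_0$ and $\omega$ large,
\begin{equation}\label{small}
|\partial_x^\alpha R(x,y)|\le C\tau^{-1}e^{\varphi(x)-\varphi(y)},\qquad|\alpha|\le a_1 .
\end{equation}

For the terms (1)--(3), each derivative in $x$ costs at most $C\mu$. After integration in $\xi$ they are bounded by $C\tau^{a_1+n-L/2}e^{\varphi'(y)\cdot(x-y)}$, and \eqref{convex} applies.

The term (4) is supported in $|x-y|\ge c\rho/2$. There we integrate the part containing $\cK_0$ by parts in $\xi$, at most $m_0+a_1+n+1$ times, at a cost of $C/\rho$ each. For large $L_0$, both parts of (4) are then bounded by $C\tau^{L-1}e^{\varphi'(y)\cdot(x-y)}$. On this region \eqref{convex} gains the factor $\tau^{-\omega c^2/16}$. We fix $\omega\ge16L/c^2$, and \eqref{small} follows.

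The kernel of $R$ is supported in $|x-y|\le\rho$, and $\tau\ge r^{-2}$. So, for any given $b$ and small $r$, the operator $R$ has norm at most $1/2$ on $\cX^{a,b}$ for all $a\le a_1$. Commuting \eqref{homotopy} with $D$ and using (b), we get $DR-RD=\eps R''$ with $R''$ tame. Choose $a_2$ so that $K$ and $R'$ map $\cX^{a_2,b}$ into $\cX^{2,b+C}$. Then choose $a_1>a_2$ so that $R''$ maps $\cX^{a_1,0}$ into $\cX^{a_2,C}$. Both numbers depend only on $n$.

Given $f$, let $f_1=(1-R)^{-1}f\in\cX^{a_1,0}$ and $v=Kf_1$. Then
\[
(1-R)Df_1=Df+\eps R''f_1,\qquad Dv-f=-KDf_1-\eps R'f_1 .
\]
The first identity bounds $Df_1$ in $\cX^{a_2,C}$ by a multiple of $\|Df\|_{C^{k_0}}+\eps\|f\|_{C^{k_0}}$. The second then bounds $Dv-f$ in $\cX^{1,C}$ by the same quantity. On $B_{(1-\delta)r}$ we have $s\ge\delta$, so $\tau^Ce^\varphi\le r^{-C'/\delta^3}$. This proves Proposition \ref{ball}. \qed

\section{The existence theorems}

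Let $U\subset Y$ be the set given by Corollary \ref{open} for $L_0=L_0(n)$.

\subsection{\it Proof of Theorem \ref{linear}.}
Take a point of $U$ as origin. By (C2), the hypotheses of Proposition \ref{ball} hold on all small balls $B_r$, with $\eps=0$ and fixed $L,T,\Gamma$. So a smooth $f$ of positive degree with $Df=0$ equals $Dv$ on $B_r$, for some $v$ of class $C^2$.

An elliptic complex has a local pseudodifferential parametrix: $1=DQ+QD+S$ with $S$ smoothing. Let $\chi$ be a cutoff equal to $1$ near $0$. Then $v'=QD(\chi v)+S(\chi v)$ is smooth near $0$, and $Dv'=D(\chi v)=f$ there. This proves (a).

For (b), let $u_*$ be a smooth section whose Taylor series at $0$ is the given formal solution. Then $f=Du_*$ vanishes to infinite order at $0$. Proposition \ref{ball} gives $v_r$ with $Dv_r=f$ and $\|v_r\|_{C^2(B_{r/2})}=O(r^P)$ for every $P$. By interior elliptic estimates $v_r$ is smooth, and each of its derivatives at $0$ tends to zero with $r$. So the $l$-jet of $u_*$ is a limit of $l$-jets of the solutions $u_*-v_r$. The $l$-jets of local solutions form a finite-dimensional vector space, which is closed. \qed

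\subsection{\it Proof of Theorem \ref{nonlinear}.}
We regard the system as real. Let $\mathbf u\in U$ be based at $0$, and let $u_*$ be a smooth function with this Taylor series. Extend the coefficients of \eqref{C} smoothly from the equation to the ambient jet space, keeping the linearization of $\cE$ as first operator. Every $u$ near $u_*$ then determines a sequence $D(u)$.

\smallskip\noindent\emph{The linear problem.}
There are $k_1$, which may be taken as large as we wish, and $c_1>0$ with the following property. If $r$ is small and
\begin{equation}\label{hyp}
\|u-u_*\|_{C^{k_1}(B_r)}\le c_1,\qquad\|\cE(u)\|_{C^{k_1}(B_r)}\le\eps\le c_1,
\end{equation}
then $D(u)$ satisfies the hypotheses of Proposition \ref{ball}, with fixed $L,T,\Gamma$ and with $C\eps$ in place of $\eps$, and
\begin{equation}\label{bianchi}
\|D(u)\,\cE(u)\|_{C^{k_0}}\le C\eps^2 .
\end{equation}
Indeed, by formal integrability, the relevant jet of $u$ at each point is within $C\eps$ of the jet of a formal solution near $\mathbf u$. This gives (b) and (c), while (a) is an open condition. The expression $D(u)\cE(u)$ and its total derivatives vanish on the prolonged equation. So do their linearizations, because $D\circ D=0$ there. This gives \eqref{bianchi}.

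\smallskip\noindent\emph{One step.}
Assume \eqref{hyp}, and also $\|u\|_{C^{10k_1}}\le C(\delta r)^{-10k_1}$. Write $\Lambda$ for any quantity of the form $r^{-C/\delta^3}$, and suppose that $\Lambda\eps$ is small. Apply Proposition \ref{ball} to $f=\cE(u)$, take the real part of $v$, and put $u'=u-v$. On $B_{(1-\delta)r}$,
\[
\|u'-u\|_{C^2}\le\Lambda\eps,\qquad\|\cE(u')\|_{C^1}\le\Lambda\eps^2 .
\]

To recover the lost derivatives, let $D_0$ be the constant coefficient principal part of the linearization of $\cE$ at $\mathbf u$. By ellipticity $D_0^*D_0$ is strongly elliptic. Its Dirichlet problem on a ball is therefore uniquely solvable, with $C^{1,1/2}$ estimates for right-hand sides in divergence form. After rescaling to the unit ball, the contraction principle gives $u''$ on $B_{(1-\delta)r}$ with
\[
D_0^*\,\cE(u'')=0,\qquad\|u''-u'\|_{C^1}\le C\|\cE(u')\|_{C^1}\le\Lambda\eps^2,
\]
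and with rescaled $C^{1,1/2}$-norm under control. This equation for $u''$ is determined and elliptic. Hence $u''$ is smooth, and $\|u''\|_{C^k}\le C_k(\delta r)^{-k}$ on $B_{(1-2\delta)r}$ for all $k$.

We have $\|u''-u\|_{C^0}\le\Lambda\eps$ and $\|\cE(u'')\|_{C^0}\le\Lambda\eps^2$. Interpolating between $C^0$ and $C^{10k_1}$ on $B_{(1-2\delta)r}$, we obtain
\begin{equation}\label{step}
\|u''-u\|_{C^{k_1}}\le\Lambda\eps^{9/10},\qquad\|\cE(u'')\|_{C^{k_1}}\le\Lambda\eps^{9/5}.
\end{equation}

\smallskip\noindent\emph{The iteration.}
Put $\delta_i=10^{-1}(i+1)^{-2}$ and $\eps_i=r^{P(3/2)^i}$ for $i\ge0$. The radii of the successive balls stay above $r/2$. For a large fixed $P$, the factor $\Lambda$ of the $i$-th step is at most $\eps_i^{-3/10}$, for all $i$.

Since $\cE(u_*)$ vanishes to infinite order at $0$, the function $u_0=u_*$ satisfies \eqref{hyp} with $\eps_0$ when $r$ is small. By \eqref{step} we obtain functions $u_i$ with
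\[
\|\cE(u_i)\|_{C^{k_1}}\le\eps_i,\qquad\|u_{i+1}-u_i\|_{C^{k_1}}\le\eps_i^{3/5}.
\]
They converge on $B_{r/2}$ to a solution of $\cE(u)=0$, which is smooth by ellipticity. Its $k_1$-jet at $0$ tends to that of $\mathbf u$ as $r\to0$. Since $k_1$ was arbitrarily large, the theorem follows. \qed

\section{Applications}

\subsection{\it The generalized integrability problem.}\label{gip}
Let $P\to M$ and $\wt P\to\wt M$ be as in the Introduction. The \emph{equation for immersions} is
\[
\cI=\big\{j^1_xf\ :\ df_x\circ e=\wt e|_W\ \text{ for some }e\in P_x,\ \wt e\in\wt P_{f(x)}\big\}\subset J^1(M,\wt M).
\]
Every element of $G$ is induced by an element of $\wt G$, so the condition holds for all $e\in P_x$ as soon as it holds for one. The solutions of $\cI$ are exactly the immersions along which $\wt P$ induces $P$.

\begin{proof}[Proof of Theorem \ref{gstructures}]
The symbol of $\cI$ at the jet determined by $(e,\wt e)$ is $\wt e\circ\wt\gog|_W\circ e^{-1}$. By hypothesis it contains no element of rank one.

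Let $\cR$ be a formally integrable equation, fibered over $M$ and contained in a prolongation of $\cI$. Its symbol lies in the prolonged symbol of $\cI$, so $\cR$ is elliptic. The projection $\cR^\infty\to M$ is continuous, open and surjective. It therefore maps the open dense set of Theorem \ref{nonlinear} onto an open dense subset of $M$. Near each point of this subset $\cR$, and hence $\cI$, has a smooth solution.
\end{proof}

For $W=V$ this says that, if $\gog$ has no element of rank one, two formally equivalent smooth $G$-structures are equivalent around generic points. Unlike in \cite{Ma}, no analytic model is needed.

\subsection{\it Infinitesimal automorphisms.}
In the linear case the hypothesis of formal integrability can be removed.

\begin{corollary}\label{any}
Let $\cD$ be any smooth linear differential operator with injective principal symbol. There is an open dense set at each point of which every finite jet of a formal solution of $\cD u=0$ is the jet of a smooth local solution.
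\end{corollary}

\begin{proof}
Define generic points as in \S\ref{generic}, using the coefficients of $\cD$. At a generic point, the germs of these coefficients generate a differential field of smooth germs. Completion to involution over this field takes finitely many steps \cite{Se}. Hence, near that point, $\cD u=0$ is equivalent, formally and smoothly, to an involutive system contained in one of its prolongations. This system is elliptic, and Theorem \ref{linear} applies to it. Such neighbourhoods cover a dense set.
\end{proof}

\begin{corollary}
Let $P\to M$ be a smooth $G$-structure such that $\gog$ contains no element of rank one. On an open dense subset of $M$, every finite jet of a formal infinitesimal automorphism of $P$ is the jet of a local infinitesimal automorphism. In particular, if the values of the formal infinitesimal automorphisms span each tangent space, then $P$ is locally homogeneous on an open dense set.
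\end{corollary}

\begin{proof}
The infinitesimal automorphisms are the solutions of a linear first order equation whose symbol at $\xi$ is $v\mapsto\xi\otimes v\bmod\gog$. This symbol is injective, so Corollary \ref{any} applies.
\end{proof}

For structures of finite type, statements of this kind go back to Nomizu and Gromov \cite{No,Gr}. The corollary extends them to all elliptic structures.

\end{document}
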